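# Uniqueness and sharp existence of solitary waves in convex Fermi–Pasta–Ulam–Tsingou chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an FPUT chain with a strictly convex potential has, up to translation, at most one solitary wave of given sign and given supersonic speed. We determine exactly the speeds at which the wave exists, and we show that it is nondegenerate. For the Hertz, Lennard-Jones and FPUT-α chains, no sign assumption is needed. The results hold for $\sigma u=K*f(u)$ with any even log-concave kernel $K$. This proves the solitary-wave case of a conjecture of Herrmann and Matthies for such kernels. We also show that the conjecture fails for general unimodal kernels.

## 1. Introduction

The FPUT chain is the system
$$\ddot r_j=V'(r_{j+1})-2V'(r_j)+V'(r_{j-1}),\qquad j\in\mathbb Z .$$
A *solitary wave* of speed $c\ne0$ is a solution $r_j=r_\infty\pm u(j-ct)$ with $0\neq u\in C_0$. Here $C_0$ is the space of continuous functions on $\mathbb R$ that vanish at infinity.

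Put $f(s)=\pm\big(V'(r_\infty\pm s)-V'(r_\infty)\big)$ and $\Lambda(x)=(1-|x|)_+$. The profile equation is $(c^2u-\Lambda*f(u))''=0$. Since $u\in C_0$, it is equivalent to
$$\sigma u=K*f(u) \tag{1}$$
with $\sigma=c^2$ and $K=\Lambda$.

### Previous results

Existence was proved by Friesecke and Wattis [FW] at prescribed energy, and by Smets and Willem [SW] at prescribed speed. These results and their extensions [SZ, H2, PR] assume superquadratic or saturable potentials. See [Ma, SK] for the Hertz chain and [HMM] for infinite-range chains.

For non-integrable chains, the best uniqueness results known to me are the following.

* Friesecke and Pego [FP] proved local uniqueness of small waves near the KdV limit.
* Herrmann and Matthies [HM1, HM2] proved local uniqueness and nondegeneracy in the high-energy limit for singular potentials. In [HM1] they conjecture uniqueness of the whole family of unimodal waves, and note that moderate speeds require new methods.
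* Herrmann and Matthies [HM3] proved uniqueness for (1) among even, nonnegative, unimodal profiles, when $K$ is strictly unimodal and $f$ is piecewise linear with two slopes.

In [HM3] it is conjectured that, for unimodal $K$ and superlinear $f$, the even, nonnegative, unimodal solutions form a unique family parametrized by $\sigma$. The model kernels there are the Gaussian, the tent $\Lambda$ and the box. All three are log-concave.

### Results

We use the following assumptions.

**(K)** $K\ge0$ is even and log-concave, and $\int K=1$.

**(F)** $f:[0,b)\to[0,\infty)$, with $0<b\le\infty$, is locally Lipschitz and strictly increasing, and $f(0)=0$. If $b<\infty$, then $F(s):=\int_0^sf\to\infty$ as $s\to b$.

**(S)** There are $\delta\in(0,b)$ and $\theta\in(0,1)$ such that $f$ has Lipschitz constant at most $\theta\sigma$ on $[0,\delta]$.

For $f\in C^1$, (S) is the supersonic condition $\sigma>f'(0)$. A *pulse* is a nonzero solution $u\in C_0$ of (1) with values in $[0,b)$. Set
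$$W(s)=F(s)-\tfrac12\sigma s^2 .$$
By (S), $W<0$ on $(0,\delta]$.

**Theorem 1.** Assume (K), (F) and (S).

**(a) Uniqueness.** There is at most one pulse up to translation. It is positive and decays exponentially. One of its translates is even and strictly decreasing on $[0,\infty)$.

**(b) Existence.** A pulse exists if and only if
$$W\text{ has a first positive zero }\zeta,\quad\text{and}\quad f(\zeta)>\sigma\zeta. \tag{E}$$
In that case $\max u\le\zeta<f(\max u)/\sigma$.

**(c) Nondegeneracy.** Suppose also that $f\in C^1$ and $f'>0$ on $(0,b)$. Let $u$ be a pulse and put $w=f'(u)$. Then the only solutions $\psi\in C_0$ of $\sigma\psi=K*(w\psi)$ are the multiples of $u'$. The operator $h\mapsto\sigma h-\sqrt w\,K*(\sqrt w\,h)$ on $L^2$ has a one-dimensional kernel and Morse index one. The even pulse is a $C^1$ function of $\sigma$ with values in $C_0$.

Condition (E) does not involve $K$. It is the Berestycki–Lions condition [BL] for a positive homoclinic orbit of $u''=\sigma u-f(u)$.

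**Corollary 2.** Assume (K) and (F), and let $f$ be convex on $[0,b)$. Put $\sigma_0=f'(0+)$ and $\sigma_\infty=\lim_{s\to b}f(s)/s$. For $\sigma>0$, a pulse exists if and only if $\sigma_0<\sigma<\sigma_\infty$, and it is unique up to translation.

**Corollary 3.** For every speed with $c^2>f'(0)$, each of the following chains has exactly one solitary wave up to translation. No assumption is made on the sign, symmetry, shape or size of the wave.

* The FPUT-α chain: $f(s)=s+s^2$.
* The Hertz chain with precompression $d\ge0$ and any exponent $\nu>1$: $f(s)=(d+s)_+^\nu-d^\nu$.
* The Lennard-Jones chain at its equilibrium spacing: $f(s)=(1-s)^{-13}-(1-s)^{-7}$, $s<1$.

In particular, Nesterenko's solitary wave in a chain of beads ($d=0$, $\nu=3/2$) is unique. For the β chain, $f(s)=s+s^3$, Corollary 2 gives exactly one positive and one negative wave at each supersonic speed. Sign-changing waves do exist for some polynomial potentials [AK].

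Corollary 2 proves the solitary-wave conjecture of [HM3] for log-concave kernels, without the shape constraint. Unimodality of the kernel alone is not enough.

**Theorem 4.** There is a convex combination $K$ of two centred Gaussians such that, for every $\sigma>0$, the equation $\sigma u=K*u^2$ has two distinct positive, even, unimodal solutions in $C_0\cap L^2$.

We do not treat periodic waves or dynamical stability.

### Method

The starting point is Herrmann's construction of wavetrains in discrete conservation laws [H1]. He writes the profile equation in terms of an averaging operator and a monotone nonlinearity, and uses the fact that both preserve a cone of unimodal functions.

Unimodality of $u$ says that $u(\cdot-a)-u$ changes sign once. We apply the same invariance to $u(\cdot-a)-v$, where $u$ and $v$ are *two different waves*. The resulting cone is not convex. However, once the position of the sign change is fixed, a rank-one correction of $K$ produces a positive kernel. A sliding argument then gives uniqueness. The other ingredient of [H1], the dual profile $f(u)$ with the Legendre transform of $F$, gives the estimates for part (b).

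The link between log-concavity and sign changes is classical [Ka]. Total positivity has been used for spectral questions about other nonlocal equations in [Al, XZZ]. Sliding and maximum principles on sets of small measure come from [BN]. Continuation to an ODE by means of nondegeneracy is used in [FL]. Symmetry alone is accessible by moving planes; see for example [Hu].

### Conventions

In the proof of Theorem 1 we replace $f$ by $f/\sigma$, so that $\sigma=1$.

By (K), $K$ is bounded, nonincreasing on $[0,\infty)$, and exponentially decaying. After changing at most two values, we may assume $\{K>0\}=(-\ell,\ell)$ with $0<\ell\le\infty$. The kernel is continuous on this interval. Log-concavity gives, for $r\ge0$,
$$t\mapsto K(t+r)/K(t)\ \text{ is nonincreasing on }[0,\ell). \tag{2}$$
In particular,
$$K(0)K(t+r)\le K(t)K(r)\qquad(t,r\ge0). \tag{3}$$

## 2. Solutions of linear equations with one sign change

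Fix $\theta\in(0,1)$ and $L>0$. Write $\varphi_-=\max(-\varphi,0)$.

**Lemma 5.** Let $\Omega\subset\mathbb R$ be an interval. Let $H:\Omega^2\to[0,M]$ satisfy $\int_\Omega H(x,y)\,dy\le1$ for all $x$, and let $0\le w\le L$. Suppose that $\varphi$ is bounded and
$$\varphi(x)=\int_\Omega H(x,y)w(y)\varphi(y)\,dy\qquad(x\in\Omega).$$
If $E=\{\varphi<0\}\cap\{w>\theta\}$ has measure less than $(1-\theta)/(ML)$, then $\varphi\ge0$.

*Proof.* We have $\varphi_-(x)\le\int H(x,y)w(y)\varphi_-(y)\,dy\le(\theta+ML|E|)\sup\varphi_-$. The factor in parentheses is less than $1$. ∎

Call a pair $(z,w)$ *admissible* if $0\ne z\in C_0$, $w$ is measurable, $0<w\le L$, and $z=K*(wz)$. Call $z$ an *upcrossing at $x_0$* if $(x-x_0)z(x)\ge0$ for all $x$. This forces $z(x_0)=0$.

Define the *pinned kernel*
$$H(x,y)=\operatorname{sgn}(x)\operatorname{sgn}(y)\left[K(x-y)-\frac{K(x)K(y)}{K(0)}\right]. \tag{4}$$
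It is symmetric, and $|H|\le K(0)$. It is also nonnegative. For $xy<0$ this is (3). For $xy>0$ it follows from
$$K(x-y)\ge K(\max(|x|,|y|))\ge K(x)K(y)/K(0).$$
Since $\int\operatorname{sgn}(y)K(y)\,dy=0$, we have
$$\int H(x,y)\,dy=\int_{-|x|}^{|x|}K\le1 .$$

Suppose that $(z,w)$ is admissible and $z(0)=0$. Then $\int Kwz=0$, so $\varphi(x)=\operatorname{sgn}(x)z(x)$ satisfies
$$\varphi(x)=\int H(x,y)w(y)\varphi(y)\,dy. \tag{5}$$
By translation, the same applies at any zero $x_0$ of $z$. We call this *pinning at $x_0$*.

**Lemma 6.** Let $(z,w)$ be admissible.

1. If $z\ge0$, then $z>0$.
2. If $z$ is an upcrossing at $x_0$, then $(x-x_0)z(x)>0$ for all $x\ne x_0$.

*Proof.* (1) If $z(x)=0$, then $z=0$ on $(x-\ell,x+\ell)$. So the zero set is open and closed, and hence empty.

(2) Take $x_0=0$, so that $\varphi\ge0$ in (5). Let $\rho=\sup\{x\ge0:K(x)=K(0)\}<\infty$. If $x,y>\rho$ and $|x-y|<\ell$, then
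$$\frac{K(x)K(y)}{K(0)}\le K(x-y)\frac{K(\min(x,y))}{K(0)}<K(x-y),$$
so $H(x,y)>0$. As in (1), $\varphi$ is either positive on $(\rho,\infty)$ or identically zero there.

For $0<x\le\rho$ we have
$$\int_\rho^\infty H(x,y)\,dy\ge\int_\rho^\infty\big(K(y-x)-K(y)\big)dy=\int_{\rho-x}^\rho K>0 .$$
In the first case, (5) therefore gives $\varphi>0$ on $(0,\infty)$. In the second case, integrate (5) over $x>\rho$ and use the symmetry of $H$. This gives $\varphi=0$ on $(0,\infty)$.

The same alternative holds on $(-\infty,0)$. Since $z\ne0$, the function $\varphi$ cannot vanish on both half-lines. Since $\int Kwz=0$, it cannot vanish on exactly one. ∎

**Proposition 7.** Let $I$ be an interval, and let $(z_t,w_t)$, $t\in I$, be admissible pairs with $t\mapsto z_t$ continuous in $C_0$. Suppose that for each compact $I'\subset I$ there is $R$ such that $w_t\le\theta$ outside $[-R,R]$ for all $t\in I'$. If one $z_t$ is an upcrossing, then all are.

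*Proof.* We may assume that $I$ is compact.

The set $P=\{t:z_t\ge0\}$ is closed. It is also open. Indeed, if $t_0\in P$, Lemma 6(1) gives $z_t>0$ on $[-R,R]$ for $t$ near $t_0$, and Lemma 5 applies with the kernel $K(x-y)$. By Lemma 6(2), $P\ne I$. Hence $P$ is empty. The same argument applies to $-z_t$, so every $z_t$ takes both signs.

A continuous function $z$ that takes both signs is an upcrossing if and only if there are no $x<y$ with $z(x)>0>z(y)$. Hence the set $U=\{t:z_t\text{ is an upcrossing}\}$ is closed.

Let $t_0\in U$, with crossing point $x_0$. Choose $\eta>0$ with $2\eta<(1-\theta)/(K(0)L)$, and enlarge $R$ so that $|x_0|+\eta<R$. By Lemma 6(2), for $t$ near $t_0$,
$$z_t<0\ \text{ on }[-R,x_0-\eta],\qquad z_t>0\ \text{ on }[x_0+\eta,R].$$
So $z_t$ has a zero in $(x_0-\eta,x_0+\eta)$. Pin at this zero. The exceptional set $E$ of Lemma 5 has measure at most $2\eta$, so $z_t$ is an upcrossing. Thus $U$ is open, and $U=I$. ∎

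## 3. Proof of Theorem 1(a)

A pulse $u$ is positive, by Lemma 6(1) with $w=f(u)/u$ (and $w=\theta$ where $u=0$).

**Uniqueness.** Let $u$ and $v$ be pulses. For $a\in\mathbb R$ put
$$z_a=u(\cdot-a)-v,\qquad w_a=\frac{f(u(\cdot-a))-f(v)}{z_a},$$
with $w_a=\theta$ where $z_a=0$. Then $z_a=K*(w_az_a)$ and $0<w_a\le L$, with $L$ independent of $a$. Choose $R$ such that $u,v\le\delta$ outside $[-R,R]$. Then
$$w_a\le\theta\quad\text{outside }[-R,R]\cup[a-R,a+R].$$

Suppose that $z_a\not\equiv0$ for every $a$. For large $|a|$,
$$z_a<0\ \text{ on }[-R,R],\qquad z_a>0\ \text{ on }[a-R,a+R]. \tag{6}$$
For large positive $a$, pin at a zero between these two intervals. The exceptional set in Lemma 5 is empty, so $z_a$ is an upcrossing.

By Proposition 7, $z_a$ is an upcrossing for every $a\in\mathbb R$. This contradicts (6) for large negative $a$. Hence $v$ is a translate of $u$.

**Shape.** Taking $v(x)=u(-x)$ shows that $u$ is symmetric about some point, which we move to $0$.

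Now take $v=u$ and $a>0$. Since $u$ is not periodic, $z_a\not\equiv0$. The argument above, with $I=(0,\infty)$, shows that each $z_a$ is an upcrossing. Since $z_a(a/2)=0$, Lemma 6(2) gives $z_a>0$ on $(a/2,\infty)$. For $0\le y<x$, the choice $a=x-y$ gives $u(y)>u(x)$.

**Decay.** Choose $\alpha>0$ such that $\kappa=\int K(y)e^{\alpha|y|}dy<1/\theta$. We have $K*e^{-\alpha|\cdot|}\le\kappa e^{-\alpha|\cdot|}$ and $f(u)\le\theta u+Ce^{-\alpha|\cdot|}$. Iterating (1) gives
$$u(x)\le\theta^n\|u\|_\infty+\frac{C\kappa}{1-\theta\kappa}\,e^{-\alpha|x|}.$$
Let $n\to\infty$. ∎

## 4. Proof of Theorem 1(c)

Let $u$ be the even pulse. Since $K$ has bounded variation, $u'=(dK)*f(u)\in C_0$. The function $p=-u'$ satisfies $p=K*(wp)$ and is an upcrossing at $0$. The weight $w$ is positive and bounded, and $w\le\theta$ outside a compact set.

**Kernel.** Suppose that $\psi\in C_0$ solves $\psi=K*(w\psi)$ and is not a multiple of $p$. Apply Proposition 7 to
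$$z_t=p\cos t+\psi\sin t,\qquad 0\le t\le\pi .$$
It follows that $-p$ is an upcrossing. This is impossible, since $p<0$ on $(-\infty,0)$ and $p>0$ on $(0,\infty)$ by Lemma 6(2).

Let $Sh=\sqrt w\,K*(\sqrt w\,h)$. If $h\in L^2$ and $Sh=h$, then $\psi=K*(\sqrt w\,h)$ lies in $C_0$ and solves $\psi=K*(w\psi)$, and $h=\sqrt w\,\psi$. Also $p\in L^1\cap L^\infty$. Hence $\ker(I-S)$ is spanned by $\sqrt w\,p$.

**Morse index.** By (5), the a.e. positive function $\sqrt w\,|p|$ is fixed by the symmetric nonnegative kernel $\sqrt{w(x)}\,H(x,y)\sqrt{w(y)}$. By Schur's test, this kernel has operator norm at most $1$ on $L^2$. By (4),
$$\langle Sh,h\rangle\le\|h\|_2^2\qquad\text{whenever }\int K\sqrt w\,h=0 .$$
So $I-S$ has Morse index at most one. For $h=\sqrt w\,|p|$ we have
$$\langle Sh,h\rangle>\langle S(\sqrt w\,p),\sqrt w\,p\rangle=\|h\|_2^2,$$
because $p$ changes sign at $0$ and $K>0$ near $0$. So the index is exactly one.

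The dependence on $\sigma$ follows from the next lemma, applied to multiples of $K$. Let $X$ be the space of even functions in $C_0$.

**Lemma 8.** Under the assumptions of (c), the map $\psi\mapsto\psi-K*(w\psi)$ is invertible on $X$. For every even $\tilde K\ge0$ close to $K$ in $L^1$, the equation $\tilde u=\tilde K*f(\tilde u)$ has an even pulse close to $u$. It depends on $\tilde K$ in a $C^1$ manner.

*Proof.* The operator $\psi\mapsto\psi-f'(0)K*\psi$ is invertible, since $0\le f'(0)<1$. The operator $\psi\mapsto K*((w-f'(0))\psi)$ is compact by Arzelà–Ascoli, since $w-f'(0)\in C_0$. So the map in the statement is Fredholm of index zero. It is injective on $X$ because $u'$ is odd.

Extend $f$ to an odd $C^1$ function. The implicit function theorem, applied to $(\tilde K,v)\mapsto v-\tilde K*f(v)$, gives a solution $\tilde u\in X$ near $u$. For $\tilde K$ close to $K$ we have $\tilde u\ge-\delta$ and $\theta\|\tilde K\|_1<1$. Then
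$$\|\tilde u_-\|_\infty\le\theta\|\tilde K\|_1\|\tilde u_-\|_\infty,$$
so $\tilde u\ge0$. ∎

## 5. Proof of Theorem 1(b)

### 5.1 An identity for the dual profile

A *front* is a continuous nonincreasing solution of (1) with $u(+\infty)=0$ and $0<u(-\infty)<b$. By dominated convergence, the limits at $\pm\infty$ of a solution with range in a compact subset of $[0,b)$ are fixed points of $f$, whenever these limits exist.

**Lemma 9.** Let $u$ be a pulse, and put $A=\max u$ and $B=f(A)$.

1. $W\le0$ on $[0,A]$.
2. If $0<s\le A$ and $f(s)=s$, then $W(s)<0$.
3. If $B<b$, then $W(B)>0$.

If instead $u$ is a front, then $W(u(-\infty))=0$.

*Proof.* Let $u$ be an even pulse and $x\ge0$, or let $u$ be a front and $x\in\mathbb R$. Put $g=f(u)$ and $q=g(x)$. Let $\mu$ be the measure on $(0,\infty)$ defined by $\mu((r,\infty))=g(x+r)$. It has mass $q$ and no atoms. For a pulse it has full support, by (a). Define
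$$T(r)=\int_r^\infty K,\qquad J(r)=\int_0^\infty K(t+r)\big(g(x-t)-q\big)dt,\qquad D=\int T\,d\mu .$$
The function $J$ is continuous.

Write $g(x+y)=\mu(\{s:s>y\})+\mathbf 1_{y<0}\,(g(x+y)-q)$. Inserting this into (1) gives
$$u(x+r)=\int T(r-s)\,d\mu(s)+J(r)\qquad(r\ge0). \tag{7}$$
Since $T(r)+T(-r)=1$, the case $r=0$ reads
$$u(x)-q=J(0)-D. \tag{8}$$

Now integrate (7) against $d\mu(r)$. By symmetry, the double integral equals $q^2/2$. The left side becomes $\int_0^qf^{-1}=qu(x)-F(u(x))$, which is the Legendre transform of $F$ at $q$. Hence
$$qu(x)-F(u(x))-\tfrac12q^2=\int J\,d\mu. \tag{9}$$
By (8), this is equivalent to
$$W(u(x))=-\tfrac12\big(J(0)-D\big)^2-\int J\,d\mu. \tag{10}$$

Put $\gamma(t)=g(x-t)$. We claim that for $k\le q$ and $r\ge0$,
$$\int_0^\infty K(t)(\gamma(t)-k)\,dt\ge0\quad\Longrightarrow\quad\int_0^\infty K(t+r)(\gamma(t)-k)\,dt\ge0. \tag{11}$$
Indeed, $\gamma(0)=q\ge k$, and $\gamma$ is unimodal or nondecreasing. So there is $t_*\in[0,\infty]$ with $\gamma\ge k$ on $(0,t_*)$ and $\gamma\le k$ on $(t_*,\infty)$. If $t_*\ge\ell$, the conclusion is immediate. Otherwise put $\lambda=K(t_*+r)/K(t_*)\ge0$. By (2),
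$$\big(K(t+r)-\lambda K(t)\big)(\gamma(t)-k)\ge0\qquad(t>0).$$
Integrating proves (11).

*Proof of (1).* If $J(0)\ge0$, then (11) with $k=q$ gives $J\ge0$, and (10) gives $W(u(x))\le0$.

If $J(0)<0$, take $k=q+2J(0)$. The first integral in (11) then vanishes, so $J(r)\ge2J(0)T(r)$. By (10),
$$W(u(x))\le-\tfrac12(J(0)-D)^2-2J(0)D=-\tfrac12(J(0)+D)^2\le0 .$$

*Proof of (2).* Choose $x\ge0$ with $u(x)=s$. Then $q=s$, and (8) gives $J(0)=D>0$. Hence $J\ge0$ and $\int J\,d\mu>0$. Now use (10).

*Proof of (3).* At $x=0$ we have $J\le0$ and $J(0)<0$. So (9) gives $F(A)>AB-B^2/2$. By convexity of $F$,
$$F(B)\ge F(A)+B(B-A)>B^2/2 .$$

*Fronts.* Let $m=u(-\infty)$, so $f(m)=m$. As $x\to-\infty$, we have $u(x)\to m$, $q\to m$ and $\sup_{r\ge0}|J(r)|\le(m-q)/2\to0$. So (9) gives $W(m)=0$. ∎

### 5.2 Necessity of (E)

Suppose that a pulse exists. If $B<b$, Lemma 9(3) shows that $\zeta$ exists and $\zeta<B$. If $B\ge b$, then $b<\infty$ and $W\to\infty$ at $b$, so the same conclusion holds.

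Since $\zeta$ is the first positive zero of $W$, we have $f(\zeta)\ge\zeta$. Suppose that equality holds. Then $f(\zeta)<B=f(A)$, so $\zeta<A$. Lemma 9(2) now gives $W(\zeta)<0$, a contradiction.

Thus (E) holds. In particular $W>0$ just to the right of $\zeta$, and Lemma 9(1) gives $A\le\zeta$. This also proves the bounds stated in (b).

### 5.3 Sufficiency of (E)

Assume (E). Choose $\zeta'\in(\zeta,b)$ and redefine $f$ to be affine with slope $1$ on $[\zeta',\infty)$. This preserves (F), (S) and (E). By §5.2, every pulse for the new $f$ is bounded by $\zeta$, so it is a pulse for the original $f$. We may therefore assume $b=\infty$.

**Lemma 10.** Let $(K_n,f_n)$ and $(K,f)$ satisfy (K), (F) and (S), with $b=\infty$, $\sigma=1$ and common $\delta,\theta$. Suppose that $K_n\to K$ in $L^1$, that $f_n\to f$ locally uniformly, and that $f$ satisfies (E). If each $(K_n,f_n)$ has a pulse, then so does $(K,f)$.

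*Proof.* Let $u_n$ be the even pulses. We have $u_n(0)>\delta$, since otherwise $\|u_n\|_\infty\le\theta\|u_n\|_\infty$. For each $s$ slightly larger than $\zeta$, we have $W_n(s)>0$ for large $n$. Lemma 9(1) therefore gives $\limsup u_n(0)\le\zeta$.

The $u_n$ are thus uniformly bounded. They are uniformly equicontinuous because $K_n\to K$ in $L^1$. So every sequence of translates of the $u_n$ has a subsequence that converges locally uniformly to a solution of $u=K*f(u)$.

Define $x_n>0$ by $u_n(x_n)=\delta$. Suppose that $x_n\to\infty$ along a subsequence. Then a subsequence of $u_n(x_n+\cdot)$ converges to a nonincreasing solution $U$ with $U(0)=\delta$ and $0\le U\le\zeta$. The only fixed point of $f$ in $[0,\delta]$ is $0$, so $U$ is a front. Its limit $m=U(-\infty)\in[\delta,\zeta]$ satisfies $W(m)=0$ and $f(m)=m$. Hence $m=\zeta$ and $f(\zeta)=\zeta$, which contradicts (E).

So $(x_n)$ is bounded. A subsequential limit $u$ of $u_n$ is even and nonincreasing on $[0,\infty)$, with $u(0)\ge\delta\ge u(\infty)$. Since $u(\infty)$ is a fixed point of $f$, it equals $0$. Hence $u$ is a pulse. ∎

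First suppose that $f\in C^1$ and $f'>0$ on $(0,\infty)$. For $0\le t\le1$ put
$$K_t(x)=c_t\,K(tx)\,e^{-(1-t)|x|},$$
with $c_t$ chosen so that $\int K_t=1$. Each $K_t$ satisfies (K). The map $t\mapsto K_t$ is continuous in $L^1$ by dominated convergence, and $K_1=K$.

For $K_0=\frac12e^{-|x|}$, equation (1) is equivalent, for bounded $u$, to $u''=u-f(u)$. The solution with $u(0)=\zeta$ and $u'(0)=0$ satisfies $\frac12u'^2+W(u)=0$. By (E), it is a pulse.

The set of $t$ for which $K_t$ has a pulse is therefore nonempty. It is open by Lemma 8 and closed by Lemma 10. So it contains $t=1$.

For general $f$, put
$$f_n(s)=n\int_0^{1/n}\big(f(s+\tau)-f(\tau)\big)\,d\tau .$$
Then $f_n\in C^1$, $f_n'>0$, $f_n(0)=0$, and $f_n\to f$ locally uniformly. For large $n$, $f_n$ satisfies (S) with constants $\delta/2$ and $\theta$. It also satisfies (E), because $W_n<0$ on $(0,\delta/2]$, $W_n\to W$ in $C^1_{\rm loc}$, and $W'(\zeta)>0$. So $(K,f_n)$ has a pulse for large $n$, and Lemma 10 completes the proof. ∎

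## 6. Proofs of the corollaries

**Proof of Corollary 2.** Let $\sigma>\sigma_0$. Then (S) holds, and $W'(s)/s=f(s)/s-\sigma$ is nondecreasing.

If $\sigma\ge\sigma_\infty$, then $W<0$ on $(0,b)$, so (E) fails. If $\sigma<\sigma_\infty$, then $W\to\infty$ at $b$, so $\zeta$ exists. In this case $W'$ is positive somewhere in $(0,\zeta)$, and hence also at $\zeta$. So (E) holds. Theorem 1 gives the claim in both cases.

Now let $0<\sigma\le\sigma_0$. A pulse would satisfy $u\ge K*u$. The function
$$N(x)=\int_{|x|}^\infty(y-|x|)K(y)\,dy$$
is nonnegative, integrable, and positive near $0$. Its distributional second derivative is $K$ minus the Dirac mass at $0$. Hence $(N*u)''=K*u-u\le0$. A concave function in $C_0$ vanishes, so $N*u=0$. This forces $u=0$, a contradiction. ∎

**Proof of Corollary 3.** In each case $f$ is convex on $[0,b)$, satisfies (F), and has $\sigma_\infty=\infty$.

We also have $f(s)\ge\sigma_0s$ for $s<0$. In the first two cases this follows from convexity on $\mathbb R$. In the third, $\sigma_0=6$, and $f'(s)=r^{-8}(13r^{-6}-7)\le6$ for $r=1-s\ge1$.

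By (1), any solitary wave therefore satisfies $c^2\|u_-\|_\infty\le\sigma_0\|u_-\|_\infty$. Since $c^2>\sigma_0$, it is a pulse. Now apply Corollary 2 with $K=\Lambda$. ∎

## 7. Proof of Theorem 4

By the scaling $u\mapsto\sigma u$, it suffices to treat $\sigma=1$. Let $\Gamma$ be the standard Gaussian density, and put $\Gamma_\varepsilon(x)=\varepsilon^{-1}\Gamma(x/\varepsilon)$. Let $Q$ be the even pulse of $Q=\Gamma*Q^2$, which exists by Corollary 2. We take
$$K=(1-\eta)\Gamma+\eta\,\Gamma_\varepsilon .$$

**A wide solution.** We have $\|K-\Gamma\|_1\le2\eta$ for every $\varepsilon$. By Lemma 8, we can fix $\eta\in(0,\frac14)$ such that, for every $\varepsilon>0$, there is an even pulse $u_1$ with $\|u_1\|_\infty<2Q(0)$.

**A narrow solution.** The substitution $u(x)=\eta^{-1}v(x/\varepsilon)$ turns the equation into
$$v=\Gamma*v^2+k*v^2,\qquad k=\frac{1-\eta}{\eta}\,\Gamma_{1/\varepsilon}. \tag{12}$$
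Work in $Y=X\cap L^2$, with the sum of the two norms. We have $\|k*v^2\|_Y\le\|k\|_Y\|v\|_2^2$, and $\|k\|_Y\to0$ as $\varepsilon\to0$.

The linearization of (12) at $(k,v)=(0,Q)$ is $\psi\mapsto\psi-2\Gamma*(Q\psi)$. It is invertible on $X$ by Lemma 8. It is then invertible on $Y$, since $\Gamma*(Q\psi)\in Y$ for all $\psi\in X$.

For small $\varepsilon$, the implicit function theorem gives a solution $v\in Y$ of (12) with $v(0)>Q(0)/2$. It is positive by (12). The corresponding pulse $u_2$ satisfies $u_2(0)>2Q(0)$, so $u_2\ne u_1$.

Both pulses are positive because $K>0$. Both lie in $L^2$ by the decay argument of §3, which does not use log-concavity.

**Unimodality.** Let $u$ be either pulse. For $a>0$, the function $\varphi_a(x)=u(x-a)-u(x+a)$ is odd. It satisfies
$$\varphi_a(x)=\int_0^\infty\big(K(x-y)-K(x+y)\big)w_a(y)\varphi_a(y)\,dy\qquad(x>0),$$
where $w_a(x)=u(x-a)+u(x+a)$. Since $K$ is strictly decreasing on $[0,\infty)$, this kernel is strictly positive. It satisfies the hypotheses of Lemma 5 on $\Omega=(0,\infty)$.

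Take $\theta=\frac12$, and choose $R$ with $u\le\frac14$ on $[R,\infty)$. Where $\varphi_a(x)<0$ we have $w_a(x)<2u(x+a)$. So the exceptional set of Lemma 5 lies in $\{x>0:x+a<R\}$. In particular, $\varphi_a\ge0$ on $(0,\infty)$ for $a\ge R$.

The set of $a>0$ for which $\varphi_a\ge0$ on $(0,\infty)$ is closed in $(0,\infty)$. It is also open. Indeed, for such $a$ we have $\varphi_a>0$ on $(0,\infty)$, because the kernel is positive and $u$ is not periodic. Given a small $\tau>0$, it follows that $\varphi_{a'}>0$ on $[\tau,R]$ for $a'$ near $a$, and Lemma 5 applies.

Thus $\varphi_a>0$ on $(0,\infty)$ for every $a>0$. This means that $u$ is strictly decreasing on $[0,\infty)$. ∎
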